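# A Uniform Semi-flat Estimate for Elliptic K3 Surfaces.

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

The semi-flat metrics of Greene, Shapere, Vafa and Yau [9] are the standard model for a Ricci-flat metric on an elliptic K3 surface with small fibres. They are explicit and flat on each smooth fibre, but they do not extend over the singular fibres. One expects the true metric to forget the singular fibres as one moves away from them, and the question is how quickly it does so.

A linear example suggests an answer. Give $E=\mathbf C/\langle 1,iT\rangle$, $T\ge1$, the flat metric of area one. Consider a bounded harmonic function on the product of $E$ with a half-plane, with mean zero on each copy of $E$. By separation of variables it decays like $e^{-2\pi d/\sqrt T}$ in the distance $d$ from the boundary, and in general no faster. So distances in the base should be measured in units of the long side of the fibre.

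The basic result for K3 surfaces is due to Gross and Wilson [11, Theorem 5.6]. They fix a Jacobian fibration with 24 fibres of type $I_1$, and glue Ooguri–Vafa metrics [19] into the semi-flat metric. When the fibres have area $\epsilon<\epsilon_0$, they show that the Ricci-flat metric is within $C_1e^{-C_2/\epsilon}$ of the glued one over compact sets of smooth fibres. The three constants depend on the Jacobian and on the compact set. Jian and Shi [15] extended this estimate across the $I_1$ fibres, and a convergent expansion about the glued metric is announced in [7]. For other singular fibres, convergence was proved in [10,12], an error smaller than any power of $\epsilon$ (modulo forms from the base) in [6], and a gluing description in [5]. All of these fix the fibration. When it is allowed to vary, the Gromov–Hausdorff limits are described in [18,23,20]. That the true exponent should be $2\pi$ times a period is predicted in [8].

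In this paper we prove an estimate which holds on all elliptic K3 surfaces at once, with absolute constants and with the best possible rate. Let $f:X\to B=\mathbf P^1$ be an elliptic K3 surface, with fibre class $F$ and discriminant $S$. It need not have a section, and its singular fibres are arbitrary. Let $\omega$ be any Ricci-flat Kähler form, and scale $\omega$ and the holomorphic 2-form $\Omega$ so that
$$\int_F\omega=1,\qquad \omega^2=\tfrac12\Omega\wedge\bar\Omega. \tag{0.1}$$
For $b\in B_0=B\setminus S$ and $\gamma\in H_1(X_b,\mathbf Z)$ we have the period $\theta_\gamma=\int_\gamma\Omega\in T^*_bB$. Three quantities enter the estimate.

* $\rho(b)$ is the distance from $b$ to $S$ in the conformal metric $\mathfrak s=\min_{\gamma\ne0}|\theta_\gamma|$.
* $T(b)\ge\sqrt3/2$ is the imaginary part of the modulus of $X_b$, taken in the usual fundamental domain.
* $w$ is the smallest of $1$ and the non-zero numbers $|\int_\Gamma\Omega|$, where $\Gamma\in H_2(X,\mathbf Z)$ and $\Gamma^2=\Gamma\cdot F=0$.

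The class $[\omega]$ determines a semi-flat metric $\omega_{SF}$ over $B_0$, and we can write $\omega=\omega_{SF}+i\partial\bar\partial u$ there. Our main result, Theorem 4.3, is that there are absolute constants $R,C_0,C_1,\dots$ such that
$$|\nabla^ku|\le C_k\,T^{-k/2}\,e^{-2\pi(\rho-R/w)}\qquad\text{wherever }\rho\ge R/w. \tag{0.2}$$

In the situation of [11] we have $w=1$ and $\rho=\rho_0/\epsilon$ for a fixed function $\rho_0$. Thus $C_2$ may be taken to be $2\pi\rho_0$, for every configuration of singular fibres (Corollary 4.4). Since nothing is held fixed in (0.2), the Jacobian may also degenerate as $\epsilon\to0$. Indeed every Ricci-flat metric on a K3 surface has an elliptic fibration, in a suitable complex structure, with $w\ge\sqrt3/2$ (Corollary 4.5).

The dependence on $\rho$ and $w$ cannot be improved. No factor tending to zero as $\rho\to\infty$ can be inserted in (0.2). One might hope for the same estimate without $w$, but this is false, and the shift $R/w$ has the right order.

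The proof uses no gluing and no model near the singular fibres. Its starting point is that the integral over $X$ of $\operatorname{tr}_\omega\omega_{SF}-2\ge0$ is bounded by an absolute constant. A maximal function argument on the compact Ricci-flat manifold $X$ converts this into a pointwise bound. An estimate of Agmon's type [1] then gives the exact decay. Passing to rescaled covers of the fibres follows [10,12], and averaging over the collapsing directions is used in [6,23].

In §1 we construct $\omega_{SF}$ and prove the integral bounds. In §2 we study the base, which is where $w$ enters. The pointwise comparison is proved in §3 and the main theorem in §4. In §5 we use Kummer surfaces to show that the theorem is sharp.

## §1. The semi-flat metric of a Kähler class.

We assume (0.1) throughout, and put $X_0=f^{-1}(B_0)$. The letters $C,c$ denote positive absolute constants, and $C_k$ depends only on $k$. Constants implied by $O(\cdot)$ may depend on $X$ and $\omega$. We write $\Delta_\omega=\operatorname{tr}_\omega i\partial\bar\partial$, and identify forms on $B$ with their pull-backs.

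Over a small disc $U\subset B_0$, choose a holomorphic section and a basis of periods $dy,\ \tau(y)dy$, with $\operatorname{Im}\tau>0$. Then $f^{-1}(U)=(U\times\mathbf C)/\langle1,\tau\rangle$ and $\Omega=dx\wedge dy$. Write $x=x_1+\tau x_2$ and $y=y_1+iy_2$ with real $x_j,y_j$. The translations $t_a$ of $(x_1,x_2)$ by $a\in\mathbf R^2/\mathbf Z^2$ are holomorphic and preserve $\Omega$. A bar over a real form or function denotes its average under these translations. This operation is well defined on $X_0$.

**Lemma 1.1.** *The section can be chosen so that*
$$\bar\omega=\beta+\eta+\mu,\qquad \beta=dx_1\wedge dx_2,\quad \eta=\operatorname{Im}\tau\,dy_1\wedge dy_2,$$
*with $\mu$ a form on the base. These forms are defined on all of $X_0$, and $\beta$ depends only on $[\omega]$. There is a unique function $v$ on $X_0$ with $\bar v=0$ and $\omega=\bar\omega+i\partial\bar\partial v$.*

*Proof.* The form $\bar\omega$ is closed, invariant, and has area one on fibres. It therefore equals $d(x_1+\sigma_1)\wedge d(x_2+\sigma_2)$ plus a form on $U$, for real functions $\sigma_j$ on $U$. The condition $\bar\omega\wedge\Omega=0$ reads $(d\sigma_1+\tau d\sigma_2)\wedge dy=0$. So $\sigma_1+\tau\sigma_2$ is holomorphic, and we use it to change the section. The forms $\eta$ and $\eta+\mu$ are the fibre integrals of $\omega^2/2$ and $\bar\omega^2/2$, so all three forms are global. Adding $i\partial\bar\partial\xi$ to $\omega$ adds $i\partial\bar\partial\bar\xi$ to $\bar\omega$, and leaves $\beta$ unchanged.

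Define $v$ by solving the equation on each fibre. Then $\omega-\bar\omega-i\partial\bar\partial v$ is closed, vanishes on fibres and has average zero. By closedness its $dy\wedge d\bar x$ coefficient is antiholomorphic on each fibre, hence constant, hence zero. Its $dy\wedge d\bar y$ coefficient is then also constant on fibres, and so is zero. $\bullet$

We set $\omega_{SF}=\beta+\eta$. The corresponding metric is
$$(\operatorname{Im}\tau)^{-1}|dx_1+\tau dx_2|^2+\operatorname{Im}\tau\,|dy|^2, \tag{1.1}$$
which is the standard semi-flat metric [11, Example 2.2] for our choice of section. Unlabelled norms and covariant derivatives on $X_0$ refer to it. The form $\eta$ is McLean's metric on $B_0$. If $dA$ is the area form of $\mathfrak s$, then $\eta=T\,dA$. The first eigenvalue of the flat fibre is $4\pi^2/T$.

Since $\omega^2=\omega_{SF}^2$, we have
$$\Lambda:=\operatorname{tr}_\omega\omega_{SF}=\operatorname{tr}_{\omega_{SF}}\omega\ge2 .$$
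We call $\mathcal E=\Lambda-2$ the *excess*. It satisfies $\mathcal E\le C|\omega-\omega_{SF}|^2$. Taking traces in Lemma 1.1 gives
$$\mu=\bar{\mathcal E}\eta\ge0,\qquad \Delta_{SF}v=\mathcal E-\bar{\mathcal E}. \tag{1.2}$$
Let
$$J(b)=-\tfrac12\int_{X_b}v\,\omega=-\tfrac12\int_{X_b}v\,i\partial\bar\partial v\ge0$$
be Aubin's functional on the fibre. Integrating $\omega^2-\bar\omega^2=i\partial\bar\partial(v(\omega+\bar\omega))$ over fibres gives $i\partial\bar\partial J=\mu$. Hence
$$\omega=\omega_{SF}+i\partial\bar\partial u,\qquad u:=v+J. \tag{1.3}$$

Expand $v=\sum_{\gamma\ne0}v_\gamma e^{2\pi i(\gamma_2x_1-\gamma_1x_2)}$, and similarly $\mathcal E$, so that $\theta_\gamma=(\gamma_1+\gamma_2\tau)dy$. By (1.1) and (1.2),
$$\big(\partial_{y_1}^2+\partial_{y_2}^2-4\pi^2|\gamma_1+\gamma_2\tau|^2\big)v_\gamma=2\operatorname{Im}\tau\;\mathcal E_\gamma . \tag{1.4}$$
The function $\varphi=\sup_{\gamma\neq0}|v_\gamma|$ is single-valued and continuous on $B_0$. Because $\mathcal E\ge0$, we have $|\mathcal E_\gamma|\le\bar{\mathcal E}$. Kato's inequality, and the fact that a supremum of subsolutions is a subsolution, now give
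$$i\partial\bar\partial\varphi\ge2\pi^2\varphi\,dA-\mu\quad\text{on }B_0. \tag{1.5}$$

We need only the following about the singular fibres [16,2]. Let $z$ be a coordinate centred at $p\in S$, and let $n_p\ge0$ be the order of the pole of the $j$-invariant. Then
$$T=\tfrac{n_p}{2\pi}\log|z|^{-1}+O(1),\qquad \eta=O(|z|^{-5/3})\,i\,dz\wedge d\bar z .$$
In particular $\rho$ is finite. Moreover $\#S\le24$ and $\sum n_p\le24$.

**Lemma 1.2.** *On each smooth fibre $v\le CT$ and $\overline{|v|}\le CT$. Near $f^{-1}(p)$ we have $|v|\le c_p\log|z|^{-1}+O(1)$, where $\sum_{p\in S}c_p\le C$.*

*Proof.* The Green's function $G$ of mean zero on the flat fibre satisfies $-CT\le G\le CT+\log^+(1/\mathrm{dist})$. Write $\omega=W\beta$ on the fibre. Then $W$ is a probability density and $v=-2G*W$. This gives $v\le CT$, and so $\overline{|v|}\le CT$. Splitting the convolution at distance $(\sup W)^{-1/2}$ gives $-v\le C(T+\log\sup W)$.

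The Hamiltonian vector field of $z$ with respect to $\Omega$ is tangent to the fibres and is holomorphic across $f^{-1}(p)$. Its $\omega$-length is therefore bounded. Its squared $\beta$-length is inversely proportional to the coefficient of $\eta$, so $W=O(|z|^{-5/3})$. We may thus take $c_p=C(1+n_p)$. $\bullet$

**Proposition 1.3.** *We have*
$$\int_X\mathcal E\,\frac{\omega^2}{2}=\int_{B_0}\mu\le C\qquad\text{and}\qquad \Phi:=\int_{B_0}\varphi\,dA\le C .$$

*Proof.* Let $\xi$ be $J$ or $\varphi$. Near $p$ we have $0\le\xi\le c_p\log|z|^{-1}+O(1)$. Let $\chi$ equal $1$ outside the discs $|z|<e^{-L}$, equal $0$ on the discs $|z|<e^{-L'}$, and be affine in $\log|z|$ in between. Then $i\partial\bar\partial\chi$ is negative on the outer circles, and has mass $\pi/(L'-L)$ on each inner circle. Hence
$$\int\chi\,i\partial\bar\partial\xi=\int\xi\,i\partial\bar\partial\chi\le\pi\sum_p\frac{c_pL'+O(1)}{L'-L}.$$
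Let $L'\to\infty$ and then $L\to\infty$. Taking $\xi=J$ bounds $\int\mu$. Taking $\xi=\varphi$ and using (1.5) bounds $\Phi$. $\bullet$

## §2. The geometry of the base.

Fix $b\in B_0$, write $\rho=\rho(b)$ and $T=T(b)$, and put $D_t=\{|y|<t\}$. Choose a basis of periods $dy,\tau dy$ at $b$ with $dy$ shortest and $y(b)=0$.

Along any path the continuation of $dy$ has length at least $\mathfrak s$. Closed $\mathfrak s$-balls about $b$ of radius less than $\rho$ are compact in $B_0$. So the inverse of $y$ continues to a holomorphic immersion
$$\iota:D_\rho\to B_0,\qquad \iota(D_t)\subseteq B_{\mathfrak s}(b,t).$$
The function $\operatorname{Im}\tau$ is positive and harmonic on $D_\rho$. By Harnack's inequality, on $D_{\rho/2}$ we have
$$T/3\le\operatorname{Im}\tau\le3T,\qquad|\tau^{(k)}|\le C_kT\rho^{-k}\ \ (k\ge1),\qquad\tfrac14|dy|\le\mathfrak s\le|dy|. \tag{2.1}$$
In particular $T(\cdot)$ is comparable to $T$ there, and the flat fibres have diameter at most $C\sqrt T$.

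For $y_0\in D_{\rho/4}$ and $t\le\rho/4$, put $y'=(y-y_0)/t$ and $x'=x/(tT)$. Then (1.1), divided by $t^2T$, becomes
$$\frac T{\operatorname{Im}\tau}\Big|dx'-\operatorname{Im}x'\,\frac{t\,\partial_y\tau}{\operatorname{Im}\tau}\,dy'\Big|^2+\frac{\operatorname{Im}\tau}T|dy'|^2 .$$
On the unit polydisc this is uniformly equivalent to the Euclidean metric, and all its derivatives are bounded. Composing with the isometries $t_a$ gives such coordinates about every point of the fibre. We call them *standard coordinates at scale $t\sqrt T$*. They are coordinates on a cover, and need not embed in $X$.

The number $w$ measures how far $\iota$ is from being injective. It is positive: $F^\perp/\mathbf ZF$ has signature $(2,18)$, so only finitely many of its isotropic vectors have period below a given bound.

**Lemma 2.1.** *There is an absolute constant $R_0$ with the following property. If $\rho(b)\ge R_0$, then distinct points of $D_1$ with the same image under $\iota$ are at least $w$ apart. Consequently $\iota$ is at most $C/w^2$-to-one on $D_1$, and if $\rho(b)\ge2R_0$ then*
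$$\int_{B_{\mathfrak s}(b,t)}dA\ge cwt\qquad\text{for }1\le t\le\rho(b)/2. \tag{2.2}$$

*Proof.* Suppose $\iota(y')=\iota(y'')$ with $y'\ne y''$. Passing to a subsegment, we may assume that $\iota([y',y''])$ is a simple closed curve. By (2.1) we can lift paths to obtain a holomorphic map $\kappa:D_{\rho/20}\to D_{\rho/2}$ with
$$\iota\circ\kappa=\iota,\qquad\kappa(y')=y'',\qquad|\kappa'|\le4 .$$
By uniqueness of lifts, $\kappa$ has no fixed point.

The form $\kappa^*dy$ is again a period, so $\kappa'=m+n\tau$ for integers $m,n$. Hence $|n|T\le4$ and $|\kappa''|\le C/\rho$. Also $|\kappa(0)|\le5$. Unless $(m,n)=(1,0)$, we have $|\kappa'(0)-1|\ge\sqrt3/2$. For large $\rho$, Rouché's theorem then gives a fixed point in $D_{10}$, which is impossible.

So $\kappa'=1$, and the cycle with period $dy$ is invariant along our closed curve. It sweeps out a torus $\Gamma$ with $\Gamma^2=\Gamma\cdot F=0$ and $|\int_\Gamma\Omega|=|y''-y'|$. Thus $|y''-y'|\ge w$.

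It follows that an $\mathfrak s$-ball of radius $w/2$, centred where $\rho\ge R_0$, has area at least $cw^2$. To get (2.2), take such balls with centres at distances $0,w,2w,\dots\le t/2$ from $b$. $\bullet$

## §3. Comparison of the two metrics.

We use the following standard facts, writing $\operatorname{avg}$ for a mean value. Suppose that a ball $B(q,10s)$, in dimension at most four, has compact closure and $\mathrm{Ric}\ge0$. Then the Bishop–Gromov inequality holds there, and so do the following.

* **(P)** [3] $\operatorname{avg}_{B(q,s)}|\xi-\operatorname{avg}_{B(q,s)}\xi|^2\le Cs^2\operatorname{avg}_{B(q,s)}|\nabla\xi|^2$.
* **(M)** [17,21] If $\xi\ge0$ is Lipschitz and $\Delta\xi\ge-A$ weakly, with $A\ge0$, then $\sup_{B(q,s/2)}\xi\le C(\operatorname{avg}_{B(q,s)}\xi^{1/2})^2+CAs^2$.
* **(C)** [4] There is a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $B(q,s)$ and supported in $B(q,2s)$, with $|\nabla\zeta|^2+|\Delta\zeta|\le C/s^2$.

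On $(X,\omega)$ these hold for all balls. For $\xi\ge0$, the maximal function $M\xi(q)=\sup_s\operatorname{avg}_{B(q,s)}\xi$ satisfies $\operatorname{Vol}\{M\xi>1\}\le C\int\xi$. For Lipschitz $\xi$, summing (P) over dyadic radii gives
$$\operatorname{avg}_{B(q,s)}|\xi-\xi(q)|^2\le Cs^2M(|\nabla\xi|^2)(q). \tag{3.1}$$

We also use the interior estimates for Ricci-flat Kähler metrics (see [22]). If such a metric is uniformly equivalent to the Euclidean one on a polydisc, then all its derivatives are bounded on a smaller polydisc.

**Proposition 3.1.** *There is an absolute constant $R_1$ such that, over any point with $\rho\ge R_1/w$,*
$$C^{-1}\omega_{SF}\le\omega\le C\omega_{SF},\qquad|\nabla^k\omega|\le C_k(\rho\sqrt T)^{-k},\qquad|\omega-\omega_{SF}|+|\bar\omega-\omega_{SF}|\le C\rho^{-2}.$$

*Proof.* Let $\rho=\rho(b)\ge R_1/w$. The constant $R_1$ will be chosen last. Put $r=10^{-3}\rho\sqrt T$, and let $U_t$ be the $\eta$-ball of radius $t$ about $b$. By (2.1), $U_{100r}\subseteq\iota(D_{\rho/4})$. The metric $\eta$ has non-negative curvature, since $\log\operatorname{Im}\tau$ is superharmonic. By (2.2) and the choice of $r$,
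$$\int_{U_r}\eta\ge cR_1,\qquad T(\cdot)\le Cr^2/R_1^2\ \text{ on }U_{100r}. \tag{3.2}$$
The difficulty is that an $\omega$-ball of radius about $r$ might reach the singular fibres through a set of very small volume. The first two steps exclude this.

*Step 1. An auxiliary function.* Let $\zeta$ be the cut-off function given by (C) for $U_r\subset U_{2r}$. Solve on $B$ the equation
$$i\partial\bar\partial\psi=2\pi\sum_pc_p\,\delta_p-\lambda\zeta\eta ,$$
where $\delta_p$ is the point mass at $p$, and the constant $\lambda$ makes the total mass zero. Then $\lambda\int\zeta\eta\le C$, so $\lambda\le C/R_1$. Near $p$ we have $\psi=2c_p\log|z|+O(1)$.

Normalise $\psi$ to have median zero on $U_{4r}$. For $l>0$, test the equation against $\min((\psi+l)_+,2l)$, which vanishes near $S$. This gives $\int_{|\psi|<l}|\nabla\psi|^2\eta\le Cl$. By (P) applied to $\min(\psi_\pm,l)$, the set $\{|\psi|\ge l\}\cap U_{4r}$ has area at most $Cr^2/l$. Integrating in $l$ and using (3.2), we get $(\operatorname{avg}_{U_{4r}}|\psi|^{1/2})^2\le Cr^2/R_1$. So by (M),
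$$|\psi|\le Cr^2/R_1\quad\text{on }U_{2r}.$$

Put $h=\psi-v$. By Lemma 1.2, $h\to-\infty$ along the singular fibres, and
$$h\ge-Cr^2/R_1,\qquad\overline{|h|}\le Cr^2/R_1\qquad\text{over }\overline{U_{2r}}. \tag{3.3}$$
On $X_0$ we have $\omega+i\partial\bar\partial h\ge\beta+(1-\lambda\zeta)\eta$, because $\mu\ge0$. We may assume $\lambda\le1/2$. Taking traces, and using the arithmetic–geometric mean inequality for the first bound, gives
$$\Delta_\omega h\ge-2\lambda\zeta,\qquad\Delta_\omega h\ge\Lambda/2-2. \tag{3.4}$$

*Step 2. A ball which stays over $U_{2r}$.* In this step gradients and balls in $X$ refer to $\omega$. The functions $H=h_+/r^2$ and $\Psi=(1+H)^{1/4}-1$ are Lipschitz on $X$. Multiply the first inequality of (3.4) by $1-(1+H)^{-1/2}$ and integrate. The result is $r^2\int|\nabla\Psi|^2\le C$. By Proposition 1.3, the function $\Theta=r^2|\nabla\Psi|^2+\mathcal E$ has $\int\Theta\le C$. Hence
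$$\operatorname{Vol}\{M\Theta>1\}\le C .$$

Put $\psi_1=c_0r^2(1-\zeta)$, where the absolute constant $c_0\in(0,1)$ is so small that $i\partial\bar\partial\psi_1\ge-\eta/2$. Then
$$\Delta_\omega(h+\psi_1)\ge-2,\qquad|\nabla\psi_1|^2\le Cr^2(2+\mathcal E).$$

Let $\sigma,\vartheta\in(0,1)$ be constants, to be fixed in that order. By Bishop–Gromov, $f^{-1}(U_{\vartheta r})$ has volume at least $c\vartheta^2R_1$. By (3.3), $H\le C/R_1$ on at least half of it. So if $R_1$ is large in terms of $\vartheta$, there is a point $q$ over $U_{\vartheta r}$ with
$$H(q)\le C/R_1,\qquad M\Theta(q)\le1,\qquad\psi_1(q)=0 .$$
Assume also $R_1\ge1/\sigma$. By (3.1), the averages of $\Psi^2$ and of $(\psi_1/r^2)^2$ over $B(q,\sigma r)$ are at most $C\sigma^2$. Since $H^{1/2}\le C(\Psi^{1/2}+\Psi^2)$, the average of $(h+\psi_1)_+^{1/2}$ is at most $C\sigma^{1/2}r$. Now (M) gives
$$h+\psi_1\le C\sigma r^2\quad\text{on }B(q,\sigma r/2).$$
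The constant here does not depend on $\vartheta$. Fix $\sigma$ so that $C\sigma\le c_0/3$. Over $\partial U_{2r}$, (3.3) gives $h+\psi_1\ge c_0r^2/2$ for large $R_1$. The connected set $B(q,\sigma r/2)$ therefore lies over $U_{2r}$, and $|h|\le r^2$ on it.

*Step 3. The Schwarz lemma.* Over $U_{2r}$ the curvature of $\omega_{SF}$ is bounded by $C/r^2$, as one sees in standard coordinates. The Chern–Lu inequality [25] gives $\Delta_\omega\log\Lambda\ge-K\Lambda$, with $K=C/r^2$. On our ball, $P=\Lambda e^{4Kh}$ is comparable to $\Lambda$. By (3.4),
$$\Delta_\omega\log P\ge K\Lambda-8K .$$
Let $\chi$ be the cut-off function given by (C) for $B(q,\sigma r/4)\subset B(q,\sigma r/2)$. At a maximum of $\chi^2P$ we have
$$0\ge K\Lambda-8K-C(\sigma r\chi)^{-2},$$
so $\chi^2P\le C$ everywhere. Thus $\omega$ and $\omega_{SF}$ are uniformly equivalent on $B(q,\sigma r/4)$.

This ball therefore contains the $\omega_{SF}$-ball about $q$ of radius $c_1r$, with $c_1$ independent of $\vartheta$. Fix $\vartheta=c_1/4$. The map $f$ is a Riemannian submersion from $\omega_{SF}$ to $\eta$, and by (3.2) its fibres here have diameter at most $Cr/R_1$. So for large $R_1$ the ball contains all of $f^{-1}(U_{c_1r/2})$. This proves the first assertion.

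*Step 4. Derivatives.* The interior estimates, in standard coordinates at scale $cr$, give $|\nabla^k\omega|\le C_kr^{-k}$ on $X_b$. For $q'\in X_b$, regard $a\mapsto(t_a^*\omega)(q')$ as a function on the flat fibre. Its Hessian is bounded by $C/r^2$, so its oscillation is at most $CT/r^2\le C\rho^{-2}$. Hence $|\omega-\bar\omega|\le C\rho^{-2}$. Finally $\bar\omega^2=(1+\bar{\mathcal E})\,\omega^2$, so $|\mu|\le C\rho^{-2}$ as well. $\bullet$

## §4. Exponential decay.

Put $\rho_1=R_1/w+1$, increasing $R_1$ when necessary. We first show that $\varphi$ controls all derivatives of $v$.

**Lemma 4.1.** *If $\rho(b)\ge\rho_1$, then on $X_b$*
$$|\nabla^kv|\le C_kw^{-2}T^{-k/2}\int_{B_{\mathfrak s}(b,1)}\varphi\,dA .$$

*Proof.* Let $K(y)$ be the maximum of $|v|$ on the fibre over $\iota(y)$. Since $t_a^*\omega$ and $\omega$ have the same volume form, $v_a=t_a^*v-v$ satisfies the linear equation
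$$(t_a^*\omega+\omega)\wedge i\partial\bar\partial v_a=0 .$$
Suppose the disc $D(y,s)$ lies in $D_1$. By Proposition 3.1, in standard coordinates at scale $s\sqrt T$ this equation is uniformly elliptic, and all derivatives of its coefficients are bounded. Apply the interior estimates for linear equations and average over $a$, noting that $v=-\int v_a\,da$. On the fibre over $\iota(y)$ we obtain
$$|\nabla^kv|\le C_kT^{-k/2}s^{-k-2}\int_{D(y,s)}K. \tag{4.1}$$

Three integrations by parts along the fibre now give
$$|v_\gamma(y)|\le C(\mathfrak s/|\theta_\gamma|)^3s^{-5}\int_{D(y,s)}K .$$
For $n\ge1$, at most $Cn^2$ periods have $|\theta_\gamma|\le n\mathfrak s$. Bounding the corresponding coefficients by $\varphi$ and summing the rest, we get
$$K(y)\le Cn^2\varphi(y)+Cn^{-1}s^{-5}\int_{D(y,s)}K .$$
Put $I(t)=\int_{D_t}K$. Integrate the last inequality over $D_t$, and take $n$ to be a large multiple of $s^{-3}$. For $t+s\le1$ this gives
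$$I(t)\le\tfrac12I(t+s)+Cs^{-6}\int_{D_1}\varphi .$$
Iterate along $t_j=1-\frac12(0.9)^j$. Since $(0.9)^6>\frac12$, we find $I(1/2)\le C\int_{D_1}\varphi$. The lemma follows from (4.1) with $s=1/2$ and the multiplicity bound of Lemma 2.1. $\bullet$

**Lemma 4.2.** *Let $N(b)=\int_{X_b}v^2\beta$. For $t\ge\rho_1+1$,*
$$\int_{\rho\ge t}N\,dA\le Ce^{-4\pi(t-\rho_1)}\int_{\rho\ge\rho_1}N\,dA .$$

*Proof.* Let $\chi$ be a Lipschitz function on $B$ supported in $\{\rho\ge\rho_1\}$, and put $\alpha=\omega+\bar\omega$. The form $\alpha\wedge i\partial\bar\partial v=\omega^2-\bar\omega^2$ is invariant under translations, and $\bar v=0$. Hence $\int\chi^2v\,\alpha\wedge i\partial\bar\partial v=0$. Integrating by parts,
$$\int i\partial(\chi v)\wedge\bar\partial(\chi v)\wedge\alpha=\int v^2\,i\partial\chi\wedge\bar\partial\chi\wedge\alpha .$$
By Proposition 3.1, $|\alpha-2\omega_{SF}|\le C\rho^{-2}$. On the left keep only the derivatives along fibres, and use the eigenvalue $4\pi^2/T$ together with $\eta=T\,dA$. We obtain
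$$4\pi^2\int(1-C\rho^{-2})\chi^2N\,dA\le\int(1+C\rho^{-2})|\nabla\chi|^2_{\mathfrak s}\,N\,dA .$$

Take $\chi$ to be the following continuous function of $\rho$. It equals $\rho-\rho_1$ on $[\rho_1,\rho_1+1]$, satisfies $\chi'=2\pi(1-C'\rho^{-2})\chi$ on $[\rho_1+1,t]$, and is constant beyond $t$. For a suitable absolute constant $C'$, the integrand on the left dominates that on the right in the middle range. Hence
$$\chi(t)^2\int_{\rho\ge t}N\,dA\le C\int_{\rho_1\le\rho\le\rho_1+1}N\,dA .$$
Since $\rho^{-2}$ is integrable at infinity, $\chi(t)\ge ce^{2\pi(t-\rho_1)}$. $\bullet$

We can now prove the main result.

**Theorem 4.3.** *There are absolute constants $R$ and $C_k$, $k\ge0$, with the following property. Let $f:X\to\mathbf P^1$ be any elliptic K3 surface, and let $\omega$ be any Ricci-flat Kähler form on $X$, normalised by (0.1). Write $\omega=\omega_{SF}+i\partial\bar\partial u$ as in (1.3). Then over every point with $\rho\ge R/w$,*
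$$|\nabla^ku|\le C_k\,\Phi\,T^{-k/2}e^{-2\pi(\rho-R/w)},$$
*where $\Phi$ is the integral of Proposition 1.3 and is bounded by an absolute constant. In particular (0.2) holds, and*
$$|\omega-\omega_{SF}|\le C\,T^{-1}e^{-2\pi(\rho-R/w)} .$$

*Proof.* Take $R=R_1+4$. By Lemma 4.1, for $\rho(b)\ge\rho_1$ we have
$$N(b)\le Cw^{-4}\Phi\int_{B_{\mathfrak s}(b,1)}\varphi\,dA .$$
By (2.1), unit balls centred where $\rho\ge\rho_1-1$ have bounded area. Fubini's theorem therefore gives
$$\int_{\rho\ge\rho_1}N\,dA\le Cw^{-4}\Phi^2 .$$

Now let $\rho(b)\ge R/w$, so that $\rho(b)\ge\rho_1+2$. Use $\varphi\le N^{1/2}$, the Cauchy–Schwarz inequality, and Lemma 4.2 with $t=\rho(b)-1$. This gives
$$\int_{B_{\mathfrak s}(b,1)}\varphi\,dA\le Cw^{-2}\Phi\,e^{-2\pi(\rho(b)-\rho_1)} .$$
Apply Lemma 4.1 again. Since $w^{-4}\le e^{4/w}$, we obtain the stated bound with $v$ in place of $u$.

Finally, $J$ is the average, under the isometries $t_a$, of the function
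$$-\tfrac12\,v\,\frac{i\partial\bar\partial v\wedge\eta}{\beta\wedge\eta},$$
which is quadratic in $v$. Since $\Phi\le C$ and the exponential is at most one, $J$ satisfies the same bounds as $v$. $\bullet$

To compare with [11], we return to the normalisation in which the volume is fixed.

**Corollary 4.4.** *Fix a Jacobian elliptic K3 surface, with arbitrary singular fibres, and a holomorphic 2-form on it. Let $\rho_0$ and $w_0$ be the quantities $\rho$ and $w$ computed from this form. Let $X$ have this Jacobian, with $\Omega$ having the same periods $\theta_\gamma$. Let $\omega_\epsilon$ be a Kähler form on $X$ with $\omega_\epsilon^2=\frac12\Omega\wedge\bar\Omega$ and fibre area $\epsilon\le w_0$. Then, wherever $\rho_0\ge R\epsilon$,*
$$|\omega_\epsilon-\omega_{SF}|\le C\,T^{-1}e^{-2\pi\rho_0/\epsilon},$$
*where $\omega_{SF}$ is the semi-flat metric of $[\omega_\epsilon]$ and $C$ is an absolute constant.*

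*Proof.* The periods of $\Omega$ on $F^\perp$ are those of the Jacobian [11, §1]. So the pair $(\omega_\epsilon/\epsilon,\Omega/\epsilon)$ satisfies (0.1), with $\rho=\rho_0/\epsilon$ and $w=1$. $\bullet$

Away from the gluing discs, the glued metric of [11] is translation invariant and has the correct volume form. By Lemma 1.1 it equals $\omega_{SF}$ there.

**Corollary 4.5.** *Every Ricci-flat metric on a K3 surface is, after scaling, Kähler for a complex structure admitting an elliptic fibration with (0.1) and $w\ge\sqrt3/2$. For this fibration,*
$$|\omega-\omega_{SF}|\le CT^{-1}e^{-2\pi\rho}\qquad\text{wherever }\rho\ge2R .$$

*Proof.* The metric is hyperkähler [13]. Only finitely many isotropic integral classes have self-dual part below a given bound. Choose a non-zero one, $F$, whose self-dual part is smallest; it is primitive. Rotate the complex structure and scale so that $\int_F\Omega=0$ and $\int_F\omega=1$.

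By Riemann–Roch, $F$ is effective. If it were not nef, reflection in a $(-2)$-curve would give an isotropic $(1,1)$-class with area in $(0,1)$, contrary to minimality. So $F$ is nef, and is the fibre class of an elliptic fibration [14].

Let $\Gamma^2=\Gamma\cdot F=0$ and $\int_\Gamma\Omega\ne0$. Adding a multiple of $F$, we may assume $|\int_\Gamma\omega|\le\frac12$. Minimality then gives $|\int_\Gamma\Omega|^2\ge\frac34$. $\bullet$

## §5. Sharpness of the estimate.

Let $E=\mathbf C/\mathbf Z[i]$ and $E'=\mathbf C/\ell(\mathbf Z+in\mathbf Z)$, with coordinates $x$ and $y$. Here $n$ is a large integer and $\ell$ is $1$ or $n^{-1/2}$. Let $X$ be the Kummer surface of $A=E\times E'$, fibred over $E'/\pm1$, with $\Omega=dx\wedge dy$. We compute on $A$, and write $\beta$ and $\eta$ for the flat area forms of the two factors.

Here $T=1$, $\mathfrak s=|dy|$, and $\rho$ is the distance to the 2-torsion points of $E'$. All periods of $\Omega$ lie in $\frac\ell2\mathbf Z[i]$, and a product of two circles has period $\ell$. So $\ell/2\le w\le\ell$.

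For each of the sixteen 2-torsion points $p\in A$ choose a rational $\nu_p\in(0,\frac14)$. Put $m=\frac12\sum\nu_p^2$ and $\lambda=m/(n\ell^2)\le m$. On the blow-up of $A$ at these points, with exceptional curves $E_p$, consider the class
$$[\beta]+(1+\lambda)[\eta]-\sum\nu_p[E_p].$$
Its square is $2n\ell^2$. For an irreducible curve in $A$, the sum of its multiplicities at the sixteen points is at most four times the larger of its degrees over $E$ and $E'$. The class is therefore ample by the Nakai–Moishezon criterion. It descends to a Kähler class on $X$, whose Ricci-flat representative $\omega$ satisfies (0.1).

If $r_p$ is the distance to $p$, then on $A$
$$\omega=\beta+(1+\lambda)\eta+i\partial\bar\partial g,\qquad g=\frac{\nu_p}{2\pi}\log r_p^2+O(1)\ \text{ near }p .$$
Thus $\omega_{SF}=\beta+\eta$ is flat and $v=g-\bar g$. As distributions on all of $A$,
$$\Delta_{SF}g=\mathcal E-\lambda,\qquad\text{and so}\qquad\int_A\mathcal E=m. \tag{5.1}$$

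**Proposition 5.1.** *There are examples with $T=1$ and $w\to0$, each containing a point where $\rho\ge1/(40w)$ and $|\omega-\omega_{SF}|\ge1/8$.*

*Proof.* Take $\ell=n^{-1/2}$ and all $\nu_p=1/8$, so that $m=1/8$. The curve $\{0\}\times E'$ has $\eta$-area $1$ and $\omega$-area $1+m-4/8=5/8$. Hence $\omega\le\frac78\eta$ on a part of this curve with $\eta$-area at least $1/4$. The set $\{\rho<1/(20\ell)\}$ has area at most $1/5$, and $1/(20\ell)\ge1/(40w)$. $\bullet$

Pulling these metrics back by $\iota$ gives Ricci-flat metrics over arbitrarily large discs which are not close to $\omega_{SF}$ over the centre. So Proposition 3.1 has no purely local version. This agrees with the expectation expressed in [11, §2].

**Proposition 5.2.** *There are examples with $T=1$ and $w\ge1/2$, and points $b$ with $\rho(b)\to\infty$, such that*
$$\max_{X_b}|\omega-\omega_{SF}|\ge ce^{-2\pi\rho(b)} .$$

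*Proof.* Take $\ell=1$. Put $\nu_p=\nu$ at the four points with $x=0$, and $\nu_p=\vartheta\nu$ at the other twelve. The small constants $\vartheta$ and $\nu$ will be independent of $n$, and $m\le8\nu^2$. The idea is that $\mathcal E$ concentrates near $x=0$, so that its first Fourier coefficient cannot cancel.

Let $G$ be the Green's function of $4\pi^2-\partial_{y_1}^2-\partial_{y_2}^2$ on $E'$. Uniformly in $n$, it is comparable to $e^{-2\pi\,\mathrm{dist}}$ at distances at least one, and has a logarithmic pole. By (5.1), equation (1.4) holds on all of $E'$. Hence $\varphi\le2G*\bar{\mathcal E}$ and $\Phi\le Cm$. Theorem 4.3 gives
$$|\omega-\omega_{SF}|\le Cm\,e^{-2\pi\rho}\qquad\text{for }\rho\ge2R. \tag{5.2}$$

We extend (5.2) to the complement of the balls $B_p=\{r_p<1/20\}$, using a barrier in the manner of [24]. Consider $Y=\{|y_2|\le2R+2\}$; the region about $y_2=n/2$ is treated in the same way. The measure $\Delta_{SF}g$ has total variation at most $2m$. The gradient of the Green's function of $A$ is bounded, uniformly in $n$, at distances at least one from the pole. So after subtracting a constant, $g$ has $L^1$ norm at most $Cm$ on the unit neighbourhood of $Y$. As $\Delta_{SF}g\ge-m$, we get $g\le Cm$ on $Y$. By (5.1) and (5.2) we also have $|g|\le Cm$ on $\partial Y$.

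Let $\chi_p$ be fixed cut-off functions, supported in $B_p$ and equal to $1$ near $p$. Choose $C'$ with $i\partial\bar\partial\sum\chi_p\log r_p^2\ge-C'\omega_{SF}$, and put
$$\psi=\sum\chi_p\log r_p^2+3C'y_2^2\quad\text{on }Y.$$
Then
$$\omega+i\partial\bar\partial(\nu\psi-g)\ge(1-C'\nu)\beta+(1+2C'\nu)\eta .$$
For small $\nu$ the right side has square at least $\omega^2$, so $\Delta_\omega(\nu\psi-g)\ge0$. Since $\omega_{SF}$ is flat, the Chern–Lu inequality gives $\Delta_\omega\log\Lambda\ge0$. Also $\Lambda=O(r_p^{-2})$, because $\omega$ is smooth on the blow-up. Therefore
$$\log\Lambda+4(\psi-g/\nu)$$
is $\omega$-subharmonic, tends to $-\infty$ at each $p$, and is at most $C$ on $\partial Y$. By the maximum principle, $\Lambda\le C$ on the part of $Y$ where all $r_p\ge1/40$.

The interior estimates now bound the derivatives of $\omega$. The linear equation
$$(\omega+\omega_{SF})\wedge(\lambda\eta+i\partial\bar\partial g)=0$$
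then bounds the $C^2$ norm of $g$ by $Cm$ on $\{|y_2|\le2R+1\}\setminus\bigcup B_p$. Together with (5.2), this gives
$$\mathcal E\le Cm^2e^{-4\pi\rho}\qquad\text{outside }\textstyle\bigcup B_p .$$
Moreover $\mathcal E\,\omega^2=-(\omega-\omega_{SF})^2$, so Stokes' theorem on the blow-up of $B_p$ gives
$$\Big|\int_{B_p}\mathcal E-\frac{\nu_p^2}2\Big|\le Cm^2 .$$

Take $b$ to be the point $y=in/4$, so that $\rho(b)=n/4$. Each 2-torsion point of $E'$ lies at distance between $\rho(b)$ and $\rho(b)+1$ from $b$. For $\gamma=(0,1)$, equation (1.4) gives
$$-\operatorname{Re}v_\gamma(b)=2\int_AG(b,y)\cos(2\pi x_1)\,\mathcal E\ \ge\ \big(c\nu^2-C\vartheta^2\nu^2-Cm^2\big)e^{-2\pi\rho(b)} .$$
Here we used that $\cos2\pi x_1\ge1/2$ on the four balls about $x=0$. Outside the sixteen balls we used $\operatorname{dist}(b,y)+\rho(y)\ge\rho(b)$.

Fix $\vartheta$, and then $\nu$, so that the bracket is positive. The $\gamma$-th Fourier coefficient of $(\omega-\omega_{SF})/\beta$ on $X_b$ is $-2\pi^2v_\gamma(b)$, and the proposition follows. $\bullet$

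**Remark 5.3.** Both propositions have $T=1$, and we have not proved that the dependence on $T$ is optimal. The factor $T^{-1}$ does agree with the Ooguri–Vafa metric, whose harmonic function differs from its mean by a relative amount of order $T^{-1}K_0(2\pi\rho)$ [11, Lemma 3.1(b)]. Theorem 4.3 says nothing within distance $R/w$ of the discriminant. For a fixed fibration that region is studied in [11,15,5].
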